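\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ess}{\mathrm{ess}}

\title[The Akemann--Ostrand Property of $\PGL_2$]{Absorption of Complementary Series and the Akemann--Ostrand Property of $\PGL_2$ over Global Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the discrete group $\PGL_2(\overline{\mathbb Q})$ has the Akemann--Ostrand property: its left-right representation is tempered modulo compact operators. The same holds over the algebraic closure of a global field of odd characteristic. It follows that every subgroup has a solid von Neumann algebra. This covers $\PSL_2(\mathbb Q)$, all Hilbert modular groups, and all irreducible lattices in a product of any number of groups $\PGL_2(k)$ over local fields of characteristic zero. We measure the failure of temperedness by how far along the complementary series one must tensor in order to remove it. If this distance is positive, we produce a reversible random walk with an excess of entropy, and we then show that no such walk exists. The first step applies to every discrete subgroup of a product of groups $\SL_2$, and does not require rapid decay.
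\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a countable group, and let $\Gamma\times\Gamma$ act on $\ell^2(\Gamma)$ by left and right translations. The diagonal subgroup fixes a vector, so this representation is not tempered unless $\Gamma$ is amenable. One may ask whether the obstruction disappears modulo compact operators. If it does, $\Gamma$ is said to have the \emph{Akemann--Ostrand property} (AO), after the case of free groups \cite{AO}. Ozawa \cite{Ozawa} proved that an exact group with (AO) has a \emph{solid} von Neumann algebra: the relative commutant of every diffuse subalgebra is amenable.

The standard source of (AO) is bi-exactness \cite[Chapter~15]{BO}, which holds for discrete subgroups of rank one groups \cite{Skandalis}. By a theorem of Sako \cite{Sako}, lattices in products of two or more rank one groups are never bi-exact. Still, an irreducible lattice in a product of groups $\PGL_2$ has no infinite subgroup with a non-amenable centralizer, so the evident obstruction to (AO) is absent. Our main result decides the question for all of these arithmetic groups at once. Throughout, $\KK$ is the algebraic closure of a global field of characteristic different from $2$.

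\begin{theorem}[Theorem \ref{main}]\label{mainIntro}
Every subgroup of $\SL_2(\KK)$ or of $\PGL_2(\KK)$ has the Akemann--Ostrand property.
\end{theorem}

The closest earlier work is the following. Drimbe, Hoff and Ioana \cite{DHI} proved that irreducible lattices in products of rank one groups have prime factors; for non-amenable factors, this is weaker than solidity. R\u adulescu states (AO) for the two-place group $\PGL_2(\mathbb Z[1/p])$ in the preprint \cite[Corollary~31]{Rad}. We have not verified that argument and do not use it. Bassi and R\u adulescu \cite{BR} obtained partial results for $\SL_3(\mathbb Z)$, and set $\SL_2(\mathbb Z[1/p])$ aside for later work. Solid group von Neumann algebras outside the bi-exact class are also the subject of the recent preprint \cite{beyond}. We know of no result on (AO) or solidity for lattices with three or more places, such as $\PSL_2(\mathbb Z[1/6])$, or for $\PSL_2(\mathbb Q)$.

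To explain the proof, consider first a group with the rapid decay property. For such a group, temperedness of a permutation representation can be tested on non-negative functions. A non-negative function of too large a norm defines a random walk, which can be studied by ergodic theory. Non-uniform lattices of higher rank contain amenable subgroups of exponential growth, so they do not have rapid decay \cite{Jol}, and taking absolute values may lose an exponential factor.

We get around this with an argument that has a parallel in Gorfine's proof of the spectral gap absorption principle \cite{Gorfine}, which builds on \cite{BS,SW}. There, representations are filtered by a decay exponent, the filtration is compatible with tensor products, and the exponent is read off from the position on a complementary series. We attach an exponent $\tau$ to a representation of the lattice, and show that tensoring with complementary series of decay rate above $\tau$ makes it tempered. Just above the threshold, the complementary series contains short vectors that are equal to $1$ on prescribed small subsets of the projective line. These vectors let us discard the directions responsible for the exponential loss \emph{before} taking absolute values. The outcome is a general criterion, in which $H$ denotes Shannon entropy.

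\begin{theorem}[Theorem \ref{criterion}]\label{criterionIntro}
Let $\Lambda$ be a discrete subgroup of a finite product of groups $\SL_2(k_i)$ over local fields of characteristic not $2$, acting on a countable set $X$. Suppose that $\ell^2(X)$ is not tempered modulo compact operators. Then there are $c>0$ and an ergodic reversible walk $\omega_n=g_n\omega_0$ at infinity of $X$ such that $2H(g_n\mid\omega_0)-H(g_n)\geq cn$ for all $n$.
\end{theorem}

To prove Theorem \ref{mainIntro}, we show that the left-right action admits no such walk. At each place, the starting point $\omega_0$ gives a M\"obius transformation, possibly degenerate, and the limit point of the walk lies on its graph. Two such graphs meet in at most two points, so two starting points compatible with $g_n$ should determine $g_n$. This is the familiar two-curve argument for Furstenberg sets, used in an information theoretic form by Lutz and Stull \cite{LS}. We exclude tangencies by a dimension count in the style of Ledrappier and Young \cite{LY}. We exclude dimension zero by a Diophantine argument, as is done for Furstenberg measures in \cite{HS}.

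As an application, we strengthen primeness to solidity for the groups at hand.

\begin{theorem}[Theorem \ref{solid}]\label{solidIntro}
The von Neumann algebra of every subgroup of $\PGL_2(\KK)$ is solid. In particular, this holds for $\PSL_2(\mathbb Q)$, for $\mathrm{SO}_3(\mathbb Q)$, and for every irreducible lattice in $\prod_{i=1}^r\PGL_2(k_i)$, where $r\geq2$ and the $k_i$ are local fields of characteristic zero.
\end{theorem}

\subsection{Structure of the Paper}
Section \ref{sec2} collects what we need on complementary series, multipliers and information. In Section \ref{sec3} we state the criterion and the entropy inequality, and deduce Theorem \ref{mainIntro} from them. They are proved in Sections \ref{sec4} and \ref{sec5}. Section \ref{sec6} contains the application.

\section{Preliminaries}\label{sec2}
The letters $C$ and $c$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants.

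\subsection{The Calkin Representation}
Let a countable group $\Lambda$ act on a countable set $X$. Let $\pi$ be the representation on $\ell^2(X)$, and $\lambda$ the regular representation. For $f\in\mathbb C[\Lambda]$, the essential norm $\|\pi(f)\|_\ess$ is the infimum, over finite $E\subset X$, of the norm of the compression of $\pi(f)$ to $\ell^2(X\setminus E)$. Composing $\pi$ with a faithful representation of the Calkin algebra gives a unitary representation $\pi_\infty$ with $\|\pi_\infty(f)\|=\|\pi(f)\|_\ess$. It is \emph{tempered} if $\|\pi_\infty(f)\|\leq\|\lambda(f)\|$ for all $f$.

\begin{definition}
A countable group $\Gamma$ has (AO) if $\pi_\infty$ is tempered for the action $(a,b)x=axb^{-1}$ of $\Gamma\times\Gamma$ on $\Gamma$.
\end{definition}

\subsection{The Complementary Series}
Let $k$ be a local field of characteristic not $2$. On vectors and matrices we use the Euclidean norm if $k$ is archimedean, and the maximum norm otherwise. Let $K<\SL_2(k)$ be the stabilizer of the norm on $k^2$, and put $\ell(g)=2\log\|g\|$. This function is symmetric and subadditive. Up to a bounded error, it is a multiple of $d(o,go)$ in the hyperbolic plane, hyperbolic $3$-space or tree of $\SL_2(k)$.

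For lines $\theta,\theta'\in\PP^1(k)$ spanned by unit vectors $w,w'$, put $\delta(\theta,\theta')=|\det(w,w')|$ and $\|g\theta\|=\|gw\|$. We normalize the absolute value so that balls of radius $r\leq 1$ have $K$-invariant measure $\asymp r^D$, with $D=2$ for $k=\mathbb C$ and $D=1$ otherwise. Let $\theta(g)$ be a line most contracted by $g$. The Cartan decomposition gives
\begin{equation}\label{cartan}
\|g\theta\|\asymp\|g\|^{-1}+\|g\|\,\delta(\theta,\theta(g)),\qquad
\|gg'\|\geq c\|g\|\|g'\|\,\delta(\theta(g),\theta(g'^{-1})).
\end{equation}
Suppose that $b_{n+1}b_n^{-1}$ is bounded and $\|b_n\|=e^{\alpha n+o(n)}$ with $\alpha>0$. Then \eqref{cartan} shows that $\theta(b_n)$ converges to a line $\theta$, and that
\begin{equation}\label{osel}
\delta(\theta(b_n),\theta)\leq e^{-2\alpha n+o(n)},\quad \|b_n\theta\|=e^{-\alpha n+o(n)},\quad \|b_n\theta'\|=e^{\alpha n+o(n)}\ \ (\theta'\neq\theta).
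\end{equation}

For $0<t<1/2$, the formula $(\rho_t(g)\psi)(\theta)=\|g^{-1}\theta\|^{-2Dt}\psi(g^{-1}\theta)$ defines a representation on smooth functions on $\PP^1(k)$. It has an invariant inner product, and the completion is irreducible. This is the spherical complementary series; see \cite[Chapter~2]{GGP}. We normalize $\|1\|=1$, so that $\langle\psi,1\rangle=\int\psi$ by $K$-invariance. Put $\varphi_t(g)=\langle\rho_t(g)1,1\rangle$. A change of variables gives
\begin{equation}\label{poisson}
\langle\rho_t(g)\psi,1\rangle=\int\psi(\theta)\|g\theta\|^{-2D(1-t)}d\theta=\varphi_t(g)\int\psi\,d\nu_g,
\end{equation}
where the last equality defines a probability measure $\nu_g$ on $\PP^1(k)$.

\begin{lemma}\label{shadow}
Fix $0<t\leq1/4$, and let $0<r<1$.
\begin{enumerate}
\item $\varphi_t\asymp e^{-Dt\ell}$, and $\nu_g\{\theta:\delta(\theta,\theta(g))>r\}\leq C(r\|g\|^2)^{-1/2}$.
\item For every finite $Z\subset\PP^1(k)$ there is a smooth function $0\leq\psi_Z\leq1$ that equals $1$ on the $r$-neighborhood of $Z$ and has norm at most $C|Z|r^{Dt}$ in $\rho_t$.
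\end{enumerate}
\end{lemma}
\begin{proof}
For (1), insert \eqref{cartan} in \eqref{poisson}. When $r\|g\|^2\geq1$, the tail is at most $C(r\|g\|^2)^{-D(1-2t)}$.

For (2), take a diagonal $a$ with $\|a\|^{-2}\asymp r$ and attracting line $\theta_0$. Fix a non-zero smooth $\psi_0\geq0$ vanishing near the repelling line. The function $\psi_1=\rho_t(a)\psi_0$ is non-negative, is supported within $C'r$ of $\theta_0$, and has the same norm as $\psi_0$. By \eqref{poisson}, $\int\psi_1\asymp r^{D(1-t)}$. The set $U=\{\kappa\in K:\delta(\kappa\theta_0,Z)\leq(C'+1)r\}$ has measure at most $C|Z|r^D$. Put
\[
\psi_Z=\Big(\int\psi_1\Big)^{-1}\int_U\rho_t(\kappa)\psi_1\,d\kappa .
\]
The same expression with $K$ in place of $U$ is the constant $1$, and the assertions follow.
\end{proof}

\subsection{Radial Multipliers}
For a function $u$ on a group, let $\|u\|_S$ be the norm of the Schur multiplier $u(g^{-1}g')$. This norm is submultiplicative and invariant under left and right translations. On any subgroup we have $\|\lambda(uf)\|\leq\|u\|_S\|\lambda(f)\|$. Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\chi(\cdot-m)=1$. The next lemma is an instance of the methods of \cite{DCH,PS}.

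\begin{lemma}\label{radial}
For fixed $0<t\leq1/4$ and all $m\geq0$, $\|\varphi_t^{\pm1}\chi(\ell-m)\|_S\leq C(m+1)e^{\mp Dtm}$.
\end{lemma}
\begin{proof}
Let $\zeta=\sigma+iu$ with $0<\sigma\leq1$. We first show that
\begin{equation}\label{expo}
\|e^{-\zeta\ell}\|_S\leq C\sigma^{-1}(1+|u|)^3.
\end{equation}
In a tree, let $p_j$ be the $j$-th vertex on the ray from $p$ to a fixed end. For $|\xi|<1$,
\[
\xi^{d(p,p')}=(1-\xi^2)\sum_{j,l\geq0}\xi^{j+l}\,1[p_j=p'_l].
\]
So this kernel has norm at most $2/(1-|\xi|^2)$, which gives \eqref{expo}.

In the archimedean case $e^{\ell(g)}=2\cosh d(o,go)$. For points $(x,y)$, $(x',y')$ of the upper half-space, $2\cosh d=A/(yy')$ with $A=|x-x'|^2+y^2+y'^2$. Hence, for $|\gamma|<\pi/2$,
\[
(2\cosh d)^{-\zeta}=\frac{e^{i\gamma\zeta}}{\Gamma(\zeta)}(yy')^\zeta\int_0^\infty s^{\zeta-1}e^{-se^{i\gamma}A}\,ds .
\]
The function $e^{-se^{i\gamma}|x|^2}$ is the Fourier transform of a measure of mass at most $1/\cos\gamma$. Also $\int_0^\infty y^{2\sigma}s^{\sigma-1}e^{-2sy^2\cos\gamma}ds=\Gamma(\sigma)(2\cos\gamma)^{-\sigma}$ for every $y$. So the Schur norm is at most $|e^{i\gamma\zeta}/\Gamma(\zeta)|\,\Gamma(\sigma)(\cos\gamma)^{-2}$. Take $\gamma$ of the sign of $u$, with $|\gamma|=\pi/2-1/(1+|u|)$. Stirling's formula gives \eqref{expo}.

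Now let $U$ be smooth and supported in $[m-1,m+1]$. Fourier inversion for $U(\ell)e^{\sigma\ell}$, with $\sigma=1/(m+1)$, gives $\|U\circ\ell\|_S\leq C(m+1)\|U\|_{C^5}$. It remains to see that $\varphi_t$ is a smooth function of $\ell$ with derivatives $O(\varphi_t)$. If $k$ is non-archimedean, $\ell$ has discrete range and we interpolate. Otherwise $\varphi_t=\int(\cosh d+x\sinh d)^{-Dt}$, integrated against a symmetric probability measure on $[-1,1]$. Its derivatives in $d$ are $O(\varphi_t)$. It is even and analytic in $d$, so it is also smooth in $\ell$ at $d=0$.
\end{proof}

\subsection{Reversible Walks and Information}
\begin{definition}
A \textbf{reversible walk} on a compact metrizable $\Lambda$-space $\Omega$ consists of a finite symmetric set $\Sigma\subset\Lambda$, a Borel map $\omega\mapsto p_\omega\in\mathrm{Prob}(\Sigma)$ and a probability measure $\mu$ on $\Omega$, such that $d\mu(\omega)p_\omega(s)$ is invariant under $(\omega,s)\mapsto(s\omega,s^{-1})$.
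\end{definition}
It defines a stationary Markov chain $\omega_n=s_n\omega_{n-1}$, $n\in\mathbb Z$, whose shift we denote by $T$. We put $g_0=1$ and $g_n=s_ng_{n-1}$, so that $\omega_n=g_n\omega_0$. Given $\omega_0$, the sequences $(g_n)_{n\geq0}$ and $(g_{-n})_{n\geq0}$ are independent and have the same law. The walk is \emph{ergodic} if $T$ is. The ergodic components of a reversible walk are reversible.

For a discrete random variable $A$ and any random variable $B$, let $i(A\mid B)\geq0$ be minus the logarithm of the conditional probability, given $B$, of the value taken by $A$. Its expectation is $H(A\mid B)$. For sequences of random variables, we write $U_n\lesssim V_n$ if $P(U_n>V_n+\epsilon n)\to0$ for every $\epsilon>0$. We write $U_n\approx V_n$ if this holds in both directions. We use two rules:
\begin{enumerate}
\item[(I1)] $i(A,A'\mid B)=i(A\mid B)+i(A'\mid A,B)$.
\item[(I2)] If $Q$ is a probability vector depending measurably on $B$, then
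\[P\big(i(A\mid B)>-\log Q(A)+u\big)\leq e^{-u}\quad\text{for all }u>0.\]
\end{enumerate}
By (I2), $i(A\mid B,B')\lesssim i(A\mid B)$. We say that $A$ is \emph{determined} by $B$ if $i(A\mid B)\approx0$. In that case $i(A'\mid B)\lesssim i(A'\mid A)$ for every $A'$. By (I2), $A$ is determined by $B$ if, with probability tending to one, it lies in a $B$-measurable set of size $e^{o(n)}$.

\section{The Akemann--Ostrand Property}\label{sec3}
We now state the main theorem and the two results from which it follows.

\begin{theorem}\label{main}
Every subgroup of $\SL_2(\KK)$ or of $\PGL_2(\KK)$ has (AO).
\end{theorem}

Let $\iota:X\to\Omega_0$ be an equivariant map to a compact metrizable $\Lambda$-space. A \emph{walk at infinity} for $\iota$ is a reversible walk on a space $\Omega$ with a continuous equivariant map $\Omega\to\Omega_0$, whose values lie almost surely in $\bigcap_E\overline{\iota(X\setminus E)}$. Here $E$ runs over the finite subsets of $X$.

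\begin{theorem}\label{criterion}
Let $\Lambda$ be a discrete subgroup of $\prod_{i\in I}\SL_2(k_i)$, where $I$ is finite and the $k_i$ are local fields of characteristic not $2$. Let $\Lambda$ act on a countable set $X$, and suppose that $\pi_\infty$ is not tempered. Then for every $\iota$ there are an ergodic walk at infinity and $c>0$ such that $2H(g_n\mid\omega_0)-H(g_n)\geq cn$ for all $n$.
\end{theorem}

We apply this in the following setting. Let $F\subset\KK$ be a global field, and let $S$ be a finite non-empty set of places containing the archimedean ones. Put
\[
\Lambda=\SL_2(\mathcal O_S)\times\SL_2(\mathcal O_S),\qquad X=\SL_2(\KK)\cap\KK^\times\mathrm{GL}_2(F),\qquad (a,b)x=axb^{-1}.
\]
For $v\in S$, let $k_v$ be the finite extension of $F_v$ obtained by adjoining all square roots. An $F$-embedding of $\KK$ in the algebraic closure of $F_v$ maps $X$ into $\SL_2(k_v)$. The group $\Lambda$ is discrete in $\prod_{v\in S}\SL_2(k_v)^2$. We record two kinds of data about $x\in X$ at each $v\in S$.

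The first is the point $z_v(x)=[x:1]\in\PP(M_2(k_v)\oplus k_v)$. The closure of $\SL_2(k_v)$ in this space is obtained by adding the points $[y:0]$ with $y$ of rank one.

For the second, let $\mathcal L$ be the countable $\Lambda$-set of subspaces of $M_2(F)$ of dimension $1$, $2$ or $3$. For $L\in\mathcal L$, let $V$ be the $k_v$-span of $x^{-1}L$. Orthogonal complements will refer to the trace form. We define a line $Y_v(x,L)\subset\mathfrak{sl}_2(k_v)$ as follows.
\begin{itemize}
\item If $\dim V=1$, it is the projection of $V$ to $\mathfrak{sl}_2$ along the scalars.
\item If $\dim V=3$, it is the projection of $V^\perp$.
\item If $\dim V=2$, it is $V\cap\mathfrak{sl}_2$ if this is a line, and otherwise the orthogonal complement of $V$ in $\mathfrak{sl}_2$.
\end{itemize}
This fails to give a line only if $V$ is the scalars or $V=\mathfrak{sl}_2$. For each $L$, that happens for at most two elements $x$, and then we put $Y_v(x,L)=*$, an isolated point. For $g=(a,b)$ we have $Y_v(gx,gL)=bY_v(x,L)b^{-1}$.

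Together, all the $z_v$ and $Y_v(\cdot,L)$ define an equivariant map $\iota$ to a compact metrizable space. For a walk at infinity we thus have equivariant functions $z_v(\omega)$ and $Y_v(\omega,L)$, and almost surely $Y_v(\omega,L)\neq*$.

\begin{theorem}\label{entropy}
Every ergodic walk at infinity for this $\iota$ satisfies
\[
\liminf_{n\to\infty}\frac1n\big(2H(g_n\mid\omega_0)-H(g_n)\big)\leq0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Any $f\in\mathbb C[\SL_2(\KK)^2]$ is supported in some $\Lambda$ as above. By Theorems \ref{criterion} and \ref{entropy}, its essential norm on $\ell^2(X)$ is at most $\|\lambda(f)\|$.

Let $x\in\SL_2(\KK)\setminus X$. The equations $ay=yb$, with $(a,b)$ in the stabilizer of $x$ in $\Lambda$, are defined over $F$ and are solved by $x$. Since $x\notin X$, they have a solution $y$ that is not proportional to $x$. All the $b$ then commute with the non-scalar matrix $x^{-1}y$, so the stabilizer is abelian. Thus $\ell^2(\SL_2(\KK)\setminus X)$ is a tempered representation of $\Lambda$, and $\SL_2(\KK)$ has (AO).

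The property passes to subgroups, by restriction to an invariant subspace. It passes to $\PGL_2(\KK)=\SL_2(\KK)/\{\pm1\}$, by lifting $f$ to its average over the center and restricting to even functions.
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{sec4}
Write $\ell_i(g)=\ell(g_i)$ for the $i$-th coordinate $g_i$ of $g$, and from now on $\ell=\sum_i\ell_i$. Since $\Lambda$ is discrete, there is $C_0$ such that
\begin{equation}\label{growth}
|\{g\in\Lambda:\ell(g)\leq R\}|\leq C_0e^{C_0R}.
\end{equation}

\subsection{The Absorption Threshold}
Define
\[
\tau=\limsup_{R\to\infty}\frac1R\log\sup\big\{\|\pi_\infty(f)\|:\supp f\subset\{\ell\leq R\},\ \|\lambda(f)\|\leq1\big\}.
\]
By \eqref{growth}, $\tau<\infty$. If $\tau\leq0$, then $\|\pi_\infty(f)\|^{2n}=\|\pi_\infty((f^**f)^{*n})\|\leq e^{o(n)}\|\lambda(f)\|^{2n}$ for every $f$, and $\pi_\infty$ is tempered. So $\tau>0$.

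Given $\beta>0$ and an integer $M\geq2\beta$, put $t_i=\beta/(2MD_i)$. Let $\sigma=\bigotimes_i\rho_{t_i}^{\otimes2M}$, where the $i$-th factor is a representation of $\SL_2(k_i)$. Let $e$ be the tensor product of the constant functions, and let $\Phi(g)=\langle\sigma(g)e,e\rangle\asymp e^{-\beta\ell(g)}$.

\begin{proposition}\label{absorb}
If $\beta>\tau$, then $\pi_\infty\otimes\sigma$ is tempered. Moreover, if $f$ is supported in $\{\ell\leq R\}$ and $R\geq2$, then $\|\lambda(f/\Phi)\|\leq CR^Ce^{\beta R}\|\lambda(f)\|$.
\end{proposition}
\begin{proof}
By irreducibility, tensor products of translates of $1$ are total in $\sigma$. The diagonal coefficient of such a vector is
\[
u(g)=\prod_{i\in I}\prod_{j=1}^{2M}\varphi_{t_i}(y_{ij}^{-1}g_iy_{ij}).
\]
Multiply each factor by $\sum_{m_{ij}}\chi(\ell(y_{ij}^{-1}g_iy_{ij})-m_{ij})=1$. This gives $u=\sum_{\mathbf m}u_{\mathbf m}$. Put $|\mathbf m|=\sum m_{ij}/(2M)$. Then $u_{\mathbf m}$ is supported in $\{\ell\leq|\mathbf m|+C\}$, and $\|u_{\mathbf m}\|_S\leq C(1+|\mathbf m|)^Ce^{-\beta|\mathbf m|}$ by Lemma \ref{radial}. Choose $\tau<\beta'<\beta$. Then for every $f$,
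\[
\|\pi_\infty(uf)\|\leq\sum_{\mathbf m}Ce^{\beta'|\mathbf m|}\|u_{\mathbf m}\|_S\|\lambda(f)\|\leq C\|\lambda(f)\|.
\]
Hence a total set of vectors of $\pi_\infty\otimes\sigma$ have diagonal coefficients that are bounded functionals on $C^*_r(\Lambda)$. These vectors are annihilated by the kernel of $\lambda$ in $C^*(\Lambda)$, so the representation is tempered.

For the second assertion, decompose $1/\Phi$ in the same way. Only the terms with $|\mathbf m|\leq R+C$ meet the support of $f$.
\end{proof}

\subsection{Discarding Directions}
We choose parameters in the following order.
\begin{itemize}
\item $0<\eta<1$ is small in terms of $\tau$ and $\Lambda$, as specified at the end of the section.
\item $M$ is an integer with $M\geq2(C_0+1)/\eta$ and $M\geq2(\tau+1)$.
\item $0<\epsilon<\min\{1,\eta\tau/(10M)\}$, and $\beta=\tau+\epsilon$.
\item $R$ is large, and $f$ is supported in $\{\ell\leq R\}$, with $\|\pi_\infty(f)\|=1$ and $\|\lambda(f)\|\leq e^{-(\tau-\epsilon)R}$.
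\end{itemize}
By the definition of $\tau$, such an $f$ exists for arbitrarily large $R$. By Proposition \ref{absorb}, $\|\lambda(f/\Phi)\|\leq e^{3\epsilon R}$. Put $u(g)=\max\{|f(g)|,|f(g^{-1})|\}$ and $\Sigma=\supp u$. Then
\begin{equation}\label{unorm}
\|u\|_2\leq\sqrt2\,e^{-(\tau-\epsilon)R},\qquad\|u\|_1\leq C_0e^{C_0R}.
\end{equation}
Put $r=e^{-\eta R}$ and $B=\lceil(C_0+1)R/\eta\rceil$. Fix finite $r/4$-dense sets $\Theta_i\subset\PP^1(k_i)$.

An \emph{edge} is a pair $(x,g)\in X\times\Sigma$, and its \emph{reverse} is $(gx,g^{-1})$. A \emph{choice} $Z$ assigns to every $x$ and $i$ a set $Z_i(x)\subset\Theta_i$ with at most $B$ elements. An edge is \emph{blocked} by $Z$ if either it or its reverse, written as $(x,g)$, satisfies
\[
\ell_i(g)\geq2\eta R\quad\text{and}\quad\delta(\theta(g_i),Z_i(x))\leq r/2\qquad\text{for some }i.
\]

\begin{lemma}\label{robust}
Let $R$ be large. For every finite $E\subset X$ there is a finitely supported function $a\geq0$ on $X$, with $a|_E=0$ and $\|a\|_2^2=2$, that has the following property. For every choice $Z$, the total weight $w(x,g)=a(x)u(g)a(gx)$ of the unblocked edges is at least $1/4$.
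\end{lemma}
\begin{proof}
Given $Z$, let $\psi_{i,x}$ be the function that Lemma \ref{shadow} attaches to $Z_i(x)$. Put
\[
\zeta(x)=\bigotimes_i\big((1-\psi_{i,x})^{\otimes M}\otimes1^{\otimes M}\big),\qquad
\zeta'(x)=\bigotimes_i\big(1^{\otimes M}\otimes(1-\psi_{i,x})^{\otimes M}\big).
\]
Both vectors are within $CBe^{-\eta\beta R/(2M)}$ of $e$, and this is at most $e^{-4\epsilon R}$ for large $R$. By \eqref{poisson},
\[
\langle\sigma(g)\zeta(x),\zeta'(gx)\rangle=\Phi(g)P(x,g)P(gx,g^{-1}),\qquad P(x,g)=\prod_i\Big(1-\int\psi_{i,x}\,d\nu_{g_i}\Big)^M.
\]
We have $0\leq P\leq1$. By Lemma \ref{shadow}, on a blocked edge
\[
P(x,g)P(gx,g^{-1})\leq Cr^{M/2}\leq Ce^{-(C_0+1)R}.
\]

As $Z$ and $x$ vary, $\zeta(x)$ and $\zeta'(x)$ take finitely many values. Together with $e$, they span a finite dimensional space $\mathcal H$. By Proposition \ref{absorb}, the compression of $(\pi\otimes\sigma)(f/\Phi)$ to $\ell^2(X)\otimes\mathcal H$ has essential norm at most $e^{3\epsilon R}$. Enlarge $E$ so that the compression to $\ell^2(X\setminus E)\otimes\mathcal H$ has norm at most $2e^{3\epsilon R}$.

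Choose finitely supported unit vectors $\xi,\xi'\in\ell^2(X\setminus E)$ with $|\langle\pi(f)\xi,\xi'\rangle|\geq1/2$. Note that
\[
\langle\pi(f)\xi,\xi'\rangle=\langle(\pi\otimes\sigma)(f/\Phi)\,\xi\otimes e,\ \xi'\otimes e\rangle.
\]
Replacing $\xi\otimes e$ by $x\mapsto\xi(x)\zeta(x)$, and $\xi'\otimes e$ by $x\mapsto\xi'(x)\zeta'(x)$, changes this number by $O(e^{-\epsilon R})$. Therefore
\[
\sum_{x,g}|\xi(x)|\,|f(g)|\,|\xi'(gx)|\,P(x,g)P(gx,g^{-1})\geq\tfrac12-O(e^{-\epsilon R}).
\]
By \eqref{unorm}, the blocked edges contribute $O(e^{-R})$. So $a=(|\xi|^2+|\xi'|^2)^{1/2}$ has the required property.
\end{proof}

Call a probability vector $p$ on $\Sigma$ \emph{spread} if, for every $i$ and every $\theta\in\PP^1(k_i)$,
\begin{equation}\label{spread}
p\{g:\ell_i(g)\geq2\eta R,\ \delta(\theta(g_i),\theta)\leq r/4\}\leq\eta.
\end{equation}
This is a closed condition on $p$.

\begin{lemma}\label{prune}
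There is a set of edges, closed under reversal and of total weight $W\geq1/5$, such that the normalized weights $p_x$ of its edges from $x$ are spread whenever they are defined.
\end{lemma}
\begin{proof}
Let $d_0(x)$ be the total weight of the edges from $x$, so that $\sum_xd_0(x)\leq2\|u\|_1$. Start with all the edges of positive weight and with all $Z_i(x)$ empty. Repeat the following two steps, giving priority to the first.
\begin{enumerate}
\item[(a)] If the remaining weight at some $x$ is positive and at most $(1-\eta)^Bd_0(x)$, delete the remaining edges from $x$ and their reverses.
\item[(b)] Suppose that for some $x$, $i$ and $\theta\in\Theta_i$, more than a fraction $\eta$ of the remaining weight at $x$ is on edges with $\ell_i(g)\geq2\eta R$ and $\delta(\theta(g_i),\theta)\leq r/2$. Then add $\theta$ to $Z_i(x)$, and delete these edges and their reverses.
\end{enumerate}
The process stops, since there are finitely many edges. Step (b) occurs at most $B$ times at each $x$, so the final $Z$ is a choice. It blocks all the edges deleted in steps (b). Steps (a) delete a total weight of at most $4(1-\eta)^B\|u\|_1=O(e^{-R})$. By Lemma \ref{robust}, $W\geq1/5$. At the end step (b) does not apply, and this gives \eqref{spread}.
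\end{proof}

\subsection{Construction of the Walk}
Let $d(x)$ be the weight of the remaining edges from $x$. The measure $d/W$ and the vectors $p_x$ define a reversible chain on a finite subset of $X\setminus E$. Let $(x,s)$ be a random edge of this chain. Since $x$ and $sx$ have the same law, Jensen's inequality gives
\begin{equation}\label{free}
H(s\mid x)+\EE\log u(s)=\EE\log\frac{d(x)}{a(x)^2}\geq\log\frac W2\geq-\log10.
\end{equation}

We now let $E$ exhaust $X$, keeping $f$ fixed. A similar passage to a measure at infinity is used in \cite{BR}. Define $p_x$ arbitrarily where $d(x)=0$. Map $X$ equivariantly to $\Omega=\Omega_0\times\mathrm{Prob}(\Sigma)^\Lambda$ by $x\mapsto(\iota(x),(p_{gx})_{g\in\Lambda})$. Let $p_\omega$ be the coordinate of $\omega$ at $g=1$, and let $\mu$ be a weak-$*$ limit point of the images of $d/W$.

This is a walk at infinity. Almost every $p_\omega$ is spread. The left side of \eqref{free} is the integral of a continuous function of $p_\omega$, so the inequality persists in the limit. We replace $\mu$ by an ergodic component that has these properties.

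\begin{lemma}\label{ambig}
There is a constant $C_1$, depending only on $\Lambda$ and its embedding, such that $H(s_1\mid g_m)\leq C_1(\eta R+\log R)$ for all $m\geq1$.
\end{lemma}
\begin{proof}
Write $g_m=g's_1$, and put $\Delta_i=\ell_i(g')+\ell_i(s_1)-\ell_i(g_m)$. Then $0\leq\Delta_i\leq2\ell_i(s_1)\leq2R$. Given $\omega_1$ and $g'$, the law of $s_1^{-1}$ is $p_{\omega_1}$. By \eqref{cartan} and \eqref{spread}, $\Delta_i\leq4\eta R+C$ with probability at least $1-\eta$. Hence $\EE\Delta_i\leq6\eta R+C$.

Revealing the integer parts of all the $\ell_i(s_1)$ and $\Delta_i$ costs entropy at most $C\log R$. Let $s$ and $s'$ be two values of $s_1$ that are compatible with these data and with $g_m$. The four-point inequality in the $i$-th hyperbolic space, applied to $o$, $g_m^{-1}o$, $s^{-1}o$ and $s'^{-1}o$, gives $\ell_i(s's^{-1})\leq\Delta_i+C$. By \eqref{growth}, at most $C\exp(C_0\sum_i\Delta_i)$ values remain.
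\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The variables $g_n,s_1,\dots,s_{j-1}$ determine $s_n\cdots s_j$. So Lemma \ref{ambig} and stationarity give
\[
H(g_n\mid\omega_0)\geq H(s_1,\dots,s_n\mid\omega_0)-H(s_1,\dots,s_n\mid g_n)\geq n\big(H(s_1\mid\omega_0)-C_1(\eta R+\log R)\big).
\]
On the other hand, comparing the law of $s_1$ with $u^2/\|u\|_2^2$,
\[
H(g_n)\leq nH(s_1)\leq n\big(2\log\|u\|_2-2\,\EE\log u(s_1)\big).
\]
With \eqref{unorm} and \eqref{free}, this yields
\[
2H(g_n\mid\omega_0)-H(g_n)\geq2n\big((\tau-\epsilon)R-C_1(\eta R+\log R)-3\big).
\]
The right side is a positive multiple of $n$ if $\eta<\tau/(2C_1)$ and $R$ is large.
\end{proof}

\section{Proof of Theorem \ref{entropy}}\label{sec5}
Fix an ergodic walk at infinity, and write $g_n=(a_n,b_n)$ and $\omega=\omega_0$. Assume that the conclusion fails. Since $H(g_n)\geq H(g_n\mid\omega)$, it follows that
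\begin{equation}\label{posent}
\liminf_{n\to\infty} H(g_n\mid\omega)/n>0.
\end{equation}
For a given $N$, let $\tilde\omega$ be a copy of $\omega$ that is conditionally independent of $\omega$ given $g_N$. The mutual information of $g_N$ with $(\omega,\tilde\omega)$ is at most twice its mutual information with $\omega$. Hence
\begin{equation}\label{copy}
2H(g_N\mid\omega)-H(g_N)\leq H(g_N\mid\omega,\tilde\omega).
\end{equation}

\begin{proposition}\label{place}
Let $v\in S$ and $\epsilon>0$. Let $L$ be a sufficiently large integer, and let $N=Ln$ with $n\to\infty$. There is a list of pairs $(a_*,b_*)\in\SL_2(k_v)^2$, of length bounded independently of $n$ and depending measurably on $(\omega,\tilde\omega)$, with the following property. With probability at least $1-\epsilon$, one of the pairs satisfies $\|a_Na_*^{-1}\|\leq e^{\epsilon N}$ and $\|b_Nb_*^{-1}\|\leq e^{\epsilon N}$ at $v$.
\end{proposition}

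\begin{proof}[Proof of Theorem \ref{entropy}]
Apply the proposition at all $v\in S$. By \eqref{growth}, with probability at least $1-|S|\epsilon$ the element $g_N$ lies in an $(\omega,\tilde\omega)$-measurable set of size $e^{C\epsilon N}$. It always lies in $\Sigma^N$. So $H(g_N\mid\omega,\tilde\omega)\leq C\epsilon N$ for large $n$, with $C$ independent of $\epsilon$. By \eqref{copy}, this contradicts our assumption.
\end{proof}

In the rest of the section we prove Proposition \ref{place}. We write $k=k_v$, $z=z_v(\omega)$ and $z_n=z_v(\omega_n)$. Terms $o(n)$ and $o(1)$ are understood in probability. In particular, a tight sequence of random variables is at most $e^{o(n)}$.

\subsection{The Easy Cases}
By Kingman's theorem, $\|a_n\|$ and $\|b_n\|$ have constant exponential growth rates. By ergodicity, $z$ is either almost surely in $\SL_2(k)$ or almost surely of the form $[y:0]$.

Consider the second case. The line $\ker y$ is equivariant for the $b_n$, so $\log\|b_n\ker y\|$ is an ergodic sum. Its summand changes sign under time reversal, and thus has mean zero. By \eqref{osel}, the growth rate of $b_n$ is zero. The image of $y$ gives the same conclusion for $a_n$, and we take $a_*=b_*=1$.

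From now on $z\in\SL_2(k)$. The sequence $z_n=a_nzb_n^{-1}$ is tight, so the two growth rates are equal, say to $\alpha$. As before, we may assume that $\alpha>0$. Let $\theta=\lim\theta(b_n)$ and $\theta_-=\lim\theta(b_{-n})$. Tightness and \eqref{osel} give $\lim\theta(a_n)=z\theta$.

It is enough to find a bounded list of lines, one of which is within $e^{-2\alpha N+\epsilon N/2}$ of $\theta(b_N)$. Indeed, given such a line, let $b_*$ have norm $\asymp e^{\alpha N}$ and contract that line most. The Cartan decomposition gives $\|b_Nb_*^{-1}\|\leq e^{\epsilon N/2+o(N)}$. We then take $a_*=b_*z^{-1}$.

Consider the event that $\theta$ is an atom of its conditional law given $\omega$. We have $\theta\circ T=b_1\theta$, so by the Markov property this event contains its preimage under $T$. It therefore has probability $0$ or $1$. If the probability is $1$, a bounded number of the heaviest atoms is a suitable list. So we assume from now on that
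\begin{equation}\label{nonatomic}
\text{the conditional law of $\theta$ given $\omega$ is almost surely non-atomic.}
\end{equation}
Then the conditional law given $z$ is also non-atomic, and $\theta_-\neq\theta$ almost surely.

\subsection{Finite Precision}
By the \emph{cell} of a point at a given scale, we mean its element in a partition into boxes of that size. The point lies in a fixed vector space or projective space over $k$.

\begin{lemma}\label{precision}
Let $\Lambda$ act linearly on $k^p$, and let $y$ be a random line with $y\circ T=s_1y$. Suppose that almost surely $\|g_n\|/\|g_ny\|\leq e^{\kappa n+o(n)}$, where the norms refer to this action and $\kappa\geq0$. Let $y_n$ be the cell of $y$ at scale $e^{-\kappa n}$. Then $h_y=\lim H(g_n\mid y)/n$ exists, and
\[
i(g_n\mid y)\approx i(g_n\mid y_n)\approx h_yn.
\]
\end{lemma}
\begin{proof}
The sequence $H(g_n\mid y)$ is subadditive, so the limit exists and is the infimum. Let $\epsilon>0$, and choose $m$ with $H(g_m\mid y)<(h_y+\epsilon)m$. Approximating the conditional law of $g_m$, we find a continuous map $y\mapsto Q_y$ to the strictly positive probability vectors on $\Sigma^m$ such that $-\EE\log Q_y(g_m)<(h_y+\epsilon)m$.

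Let $y_*$ be a marked point of the cell of $y$ at scale $e^{-(\kappa+\epsilon)n}$. By hypothesis, the distance between $g_jy_*$ and $g_jy$ tends to zero, uniformly in $j\leq n$. Cut the first $n$ steps into blocks of length $m$, with shorter blocks at the two ends. Predict the product over the block that starts at time $j$ by $Q_{g_jy_*}$, and the two short blocks by uniform distributions. Averaging over the $m$ possible offsets gives a $y_*$-measurable probability vector $Q$ with
\[
-\log Q(g_n)\leq-\frac1m\sum_{j<n}\log Q_{g_jy_*}(g_m\circ T^j)+O(1)\lesssim(h_y+\epsilon)n.
\]
The last step uses uniform continuity and the ergodic theorem. There are at most $e^{C\epsilon n}$ possibilities for $y_*$ given $y_n$. So (I2) gives $i(g_n\mid y)\lesssim i(g_n\mid y_n)\lesssim h_yn$.

Finally, the variables $i(g_n\mid y)/n$ are uniformly integrable by (I2), and their expectations are at least $h_y$. So they converge to $h_y$ in probability.
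\end{proof}

Write $y^{(m)}$ for the cell of a point $y$ at scale $e^{-2\alpha m}$. Put
\[
h=\lim H(g_n)/n,\qquad q=\lim H(g_n\mid z)/n,\qquad d=h-q\geq0.
\]
By \eqref{posent}, $q>0$. The \emph{jet} of $z$ at $\theta$ is the point $J=[w:zw]\in\PP^3(k)$, where $w$ spans $\theta$. We define $J_-$ in the same way from $\theta_-$.

We apply Lemma \ref{precision} three times: to the trivial action, to $[z:1]$ with $\kappa=2\alpha$, and to $J_-$ with the action $b\oplus a$. In the last case we may take $\kappa=0$, by \eqref{osel} and because $\theta_-\neq\theta$. There are then only boundedly many cells, so $h_{J_-}=h$. We obtain
\begin{equation}\label{rates}
i(g_n)\approx i(g_n\mid J_-)\approx hn,\qquad i(g_n\mid z)\approx i(g_n\mid z^{(n)})\approx qn.
\end{equation}

Let $g^1,g^2,g^3$ be copies of the forward trajectory that, given $z$, are independent of each other and of the original process. Denote their limit lines by $\theta_j$ and their jets by $J_j$. The lines $\theta_1,\theta_2,\theta_3,\theta_-$ are almost surely distinct. By \eqref{osel}, $g^j_m$ determines $\theta_j^{(m)}$ and $(z\theta_j)^{(m)}$.

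\subsection{Positivity of the Dimension}
This is the only point at which we use arithmetic beyond discreteness.

\begin{lemma}\label{dioph}
$d>0$.
\end{lemma}
\begin{proof}
Suppose that $d=0$. Three lines and their images determine $z$ up to sign, so $G_m=(g^1_m,g^2_m,g^3_m)$ determines $z^{(m)}$. By (I1) and \eqref{rates},
\[
i(z^{(m)})\approx i(G_m)-i(G_m\mid z^{(m)})\lesssim3hm-3qm=0.
\]
Fix a large integer $M$. By stationarity, $i(g_n\mid z,z_n^{(Mn)})\gtrsim qn$. Since $q>0$, with probability tending to one there are $g,g'\in\Sigma^n$ with $g'\neq\pm g$ and $\|gz-g'z\|\leq e^{-\alpha Mn}$. The linear map $y\mapsto gy-g'y$ on $M_2(F)$ is not zero, so one of its entries is a non-zero linear form that is small at $z$.

Call the \emph{size} of a linear form over $\mathcal O_S$ the largest absolute value of a coefficient at a place of $S$. Choose $A$, independently of $M$, so that the form just found has size at most $A^n$, and so that composing with an element of $\Sigma$ multiplies sizes by at most $A$. Let $\mathcal F_j(z)$ be the $F$-span of the forms $\phi$ over $\mathcal O_S$ that have size at most $A^j$ and satisfy $|\phi(z)|\leq e^{-\alpha Mn}$. These spaces increase with $j$, and
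\begin{equation}\label{shift}
\mathcal F_j(z)\circ s^{-1}\subset\mathcal F_{j+1}(sz)\qquad(s\in\Sigma).
\end{equation}
We have seen that $\mathcal F_n(z)\neq0$ with probability tending to one.

Suppose that $\mathcal F_{2n}(z)$ has dimension $4$. By the product formula, the determinant of four independent spanning forms has absolute value at least $e^{-Cn}$ at $v$. Cramer's rule then gives $\|z\|\leq e^{Cn-\alpha Mn}$, with $C$ independent of $M$. For large $M$ this contradicts $\det z=1$. So $\mathcal F_{2n}(z)$ is a proper subspace.

For each $z$, we have $\mathcal F_{j-1}(z)=\mathcal F_{j+1}(z)$ for all but at most $8$ values of $j$. When this equality holds, \eqref{shift} gives $\mathcal F_j(sz)=\mathcal F_j(z)\circ s^{-1}$ for all $s\in\Sigma$. Choose $n<j<2n$ so that it holds with probability $1-O(1/n)$. Let $L_n(\omega)$ be the common kernel of $\mathcal F_j(z)$ when this belongs to $\mathcal L$, and a fixed element of $\mathcal L$ otherwise. Then $P(L_n(\omega_1)=s_1L_n(\omega_0))\to1$. So the lines $Y_n(\omega)=Y_v(\omega,L_n(\omega))$ satisfy, for each fixed $m$,
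\begin{equation}\label{almost}
P\big(Y_n(\omega_m)=b_mY_n(\omega_0)b_m^{-1}\big)\to1\qquad(n\to\infty).
\end{equation}

For a line $Y\subset\mathfrak{sl}_2(k)$ and $\theta'\in\PP^1(k)$, put $Q_Y(\theta')=|\det(w,yw)|$, where $y\in Y$ and $w\in\theta'$ have norm one. The Cartan decomposition gives $\|byb^{-1}\|\geq c\|b\|^2Q_Y(\theta(b))$. Applying this also to $b^{-1}$, we get
\begin{equation}\label{twoway}
\|b\|^4\,Q_Y(\theta(b))\,Q_{bYb^{-1}}(\theta(b^{-1}))\leq C.
\end{equation}
Since $Q_Y$ is the absolute value of a binary quadratic form of norm $\asymp1$, the set $\{Q_Y\leq u\}$ is covered by two balls of radius $C\sqrt u$. By \eqref{nonatomic}, there is therefore $u>0$ such that, for all large $m$ and every measurable $Y(\omega)$,
\[
P\big(Q_{Y(\omega_0)}(\theta(b_m))>u\big)\geq0.9.
\]
By reversibility, the same holds for $Q_{Y(\omega_m)}(\theta(b_m^{-1}))$. Since $\|b_m\|\to\infty$, this contradicts \eqref{almost} and \eqref{twoway}.
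\end{proof}

\subsection{Transversality}
Recall that $N=Ln$. We assume that $L\geq5$.

\begin{lemma}\label{fibers}
We have
\[
i(g_N\mid z^{(2n)})\gtrsim hN-2dn\qquad\text{and}\qquad i(z^{(2n)}\mid z^{(n)},J,g_n)\gtrsim dn.
\]
\end{lemma}
\begin{proof}
An element of $\SL_2(k)$ is determined by its value on a vector and the image of a line not containing that vector. So $(J_-,g^1_m)$ determines $z^{(m)}$. By conditional independence and \eqref{rates},
\[
i(z^{(m)}\mid J_-)\approx i(g^1_m\mid J_-)-i(g^1_m\mid J_-,z^{(m)})\lesssim hm-i(g^1_m\mid z)\approx dm.
\]
Put $W=(J_-,g_{-n})$, and let $N'\in\{2n,N\}$. Shifting time by $n$, we see that $i(g_{N'}\mid W)$ has the same law as $i(g_{N'+n}\mid J_-,g_n)$. By \eqref{rates}, this is $\gtrsim h(N'+n)-hn=hN'$. Therefore
\[
i(g_{N'}\mid W,z^{(m)})\gtrsim hN'-dm\qquad(m=n,2n).
\]
Taking $N'=N$ and $m=2n$ gives the first assertion. Taking $N'=2n$ and $m=n$ gives
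\begin{align*}
i(z^{(2n)}\mid W,z^{(n)})&\geq i(g_{2n}\mid W,z^{(n)})-i(g_{2n}\mid W,z^{(n)},z^{(2n)})\\
&\gtrsim(2h-d)n-2qn=dn.
\end{align*}
The second assertion follows by reversing time.
\end{proof}

The next lemma says that knowing the trajectory does not reveal the jet.

\begin{lemma}\label{jet}
$i(J^{(2n)}\mid g_N)\gtrsim dn$.
\end{lemma}
\begin{proof}
Put $\mathcal C=(z^{(n)},g^1_n,g^2_n,g^3_n)$ and $r=e^{-2\alpha n}$. We first note that two of the trajectories can be dropped from the conditioning. Let $U$ be a function of $z$ and $g^j$ that includes $z^{(n)}$. Let $G$ consist of the two elements $g^l_n$ with $l\neq j$. By \eqref{rates} and conditional independence, $i(G\mid U)\approx2qn$. Applying this to $U$ and to $(U,U')$, for any discrete function $U'$ of $z$ and $g^j$, we obtain from (I1)
\begin{equation}\label{drop}
i(U'\mid U,G)\approx i(U'\mid U).
\end{equation}

Let $z_*\in\SL_2(k)$ be a marked point of the cell $z^{(n)}$, and let $V=z_*^{-1}z-1$. Then $\|V\|\leq r^{1-o(1)}$ and $|\operatorname{tr}V|=|\det V|\leq r^{2-o(1)}$. Let $w_j$ be a unit vector spanning $\theta(b^j_n)$, chosen as a function of $g^j_n$. Put
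\[
\gamma_{jl}=\det(w_j,Vw_l),\qquad A_{jl}=\gamma_{jl}^{(2n)}.
\]
We have $\gamma_{jl}-\gamma_{lj}=\operatorname{tr}V\cdot\det(w_j,w_l)$. So, up to errors $r^{2-o(1)}$, the $\gamma_{jl}$ are the values of a symmetric bilinear form, and this form determines $V$. The vectors $w_1,w_2,w_3$ approximate three distinct lines. Given $\mathcal C$, the following therefore hold.
\begin{enumerate}
\item[(i)] The triple $(A_{12},A_{13},A_{23})$ and the cell $z^{(2n)}$ determine each other. Indeed, $w_3$ is a combination of $w_1$ and $w_2$ with coefficients of absolute value $e^{o(n)}$ and with inverses of absolute value $e^{o(n)}$, so $\gamma_{11}$ and $\gamma_{22}$ can be solved for.
\item[(ii)] The cell $J_j^{(2n)}$ determines the two variables $A_{lm}$, $l<m$, with $j\in\{l,m\}$. Indeed, it gives the restriction of $V$ to $\theta_j$ up to $r^{2-o(1)}$, and $w_j$ is within $r^{1-o(1)}$ of $\theta_j$. So it gives $Vw_j$ up to $r^{2-o(1)}$.
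\end{enumerate}
By (i), (ii), \eqref{drop} and Lemma \ref{fibers},
\[
i(A_{12}\mid\mathcal C,A_{13},A_{23})\gtrsim i(z^{(2n)}\mid\mathcal C,J_3)\approx i(z^{(2n)}\mid z^{(n)},g^3_n,J_3)\gtrsim dn.
\]
In the same way, $i(A_{13}\mid\mathcal C,A_{12},A_{23})\gtrsim dn$. By (I1), the pair $A=(A_{12},A_{13})$ satisfies $i(A\mid\mathcal C)\gtrsim2dn$.

We now add $g^1_N$ to the conditioning. By stationarity, $i(g^1_N\mid\mathcal C)\lesssim h(N-n)$. By (i), \eqref{drop}, \eqref{rates} and Lemma \ref{fibers},
\[
i(g^1_N\mid\mathcal C,A)\gtrsim i(g_N^1\mid z^{(2n)},g_n^1)\gtrsim hN-2dn-qn.
\]
Consequently
\[
i(A\mid\mathcal C,g^1_N)=i(A\mid\mathcal C)+i(g^1_N\mid\mathcal C,A)-i(g^1_N\mid\mathcal C)\gtrsim(h-q)n=dn.
\]
By (ii), $i(J_1^{(2n)}\mid g^1_N)\gtrsim i(A\mid\mathcal C,g^1_N)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{place}]
Keep $r=e^{-2\alpha n}$, and let $\tilde z=z_v(\tilde\omega)$. Let $(w,w')$ be a basis obtained from the standard one by an element of $K$, chosen as a function of $g_N$, such that $w$ spans $\theta(b_N)$. By \eqref{osel}, $g_N$ and $(zw)^{(2n)}$ determine $J^{(2n)}$. By Lemmas \ref{dioph} and \ref{jet}, with probability tending to one the cell of $\tilde zw$ has conditional probability at most $e^{-dn/2}$ given $g_N$. A ball of radius $r^2$ meets boundedly many cells, and $z,\tilde z$ are independent given $g_N$. So, with probability tending to one,
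\begin{equation}\label{apart}
\|\tilde zw\pm zw\|>r^2\quad\text{for both signs.}
\end{equation}

Put $y=z^{-1}\tilde z$, and write $yw=y_{11}w+y_{21}w'$ and $yw'=y_{12}w+y_{22}w'$. Both $y$ and $b_Nyb_N^{-1}=(g_Nz)^{-1}(g_N\tilde z)$ are tight. Hence $|y_{21}|\leq r^{L-o(1)}$. By \eqref{apart}, $|y_{11}\pm1|\geq r^{2+o(1)}$ for both signs. Since $y_{11}y_{22}=1+y_{12}y_{21}$, it follows that $|y_{11}-y_{22}|\geq r^{2+o(1)}$.

The vector $w+xw'$ is an eigenvector of $y$ if and only if
\[
y_{12}x^2+(y_{11}-y_{22})x-y_{21}=0.
\]
As $L\geq5$, the contraction principle gives a root in $k$ with $|x|\leq r^{L-2-o(1)}$. So $y$ is not scalar, and $\theta(b_N)$ is within $e^{-2\alpha N+4\alpha N/L+o(N)}$ of one of its at most two eigenlines. These lines depend only on $(\omega,\tilde\omega)$. For $L>8\alpha/\epsilon$, they form the required list.
\end{proof}

\section{Solid Factors From Arithmetic Groups}\label{sec6}
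We use two known results. Countable linear groups are exact \cite{GHW}. The von Neumann algebra of an exact group with (AO) is solid \cite[Theorem~6]{Ozawa}.

\begin{theorem}\label{solid}
The algebra $L(\Gamma)$ is solid for every subgroup $\Gamma$ of $\PGL_2(\KK)$. In particular, the following groups have (AO) and solid von Neumann algebras:
\begin{enumerate}
\item $\PSL_2(R)$ for every subring $R\subset\overline{\mathbb Q}$, and $\mathrm{SO}_3(R)$ for every subring $R\subset\overline{\mathbb Q}\cap\mathbb R$;
\item every irreducible lattice in $\prod_{i=1}^r\PGL_2(k_i)$, where $r\geq2$ and the $k_i$ are local fields of characteristic zero.
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion follows from Theorem \ref{main} and the two results above. The groups in (1) embed in $\PGL_2(\overline{\mathbb Q})$, since $\mathrm{SO}_3$ is a form of $\PGL_2$. By Margulis' arithmeticity theorem \cite[Chapter~IX]{Margulis}, a lattice as in (2) is contained in the group of $F$-points of an $F$-form of $\PGL_2$, for some number field $F$. So it also embeds in $\PGL_2(\overline{\mathbb Q})$.
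\end{proof}

Irreducibility is necessary in (2), since a reducible lattice contains two commuting non-amenable subgroups. None of the lattices in (2) is bi-exact \cite{Sako}, and their rank $r$ is arbitrary.

\begin{remark}
We do not treat subgroups of $\PGL_2(\mathbb C)$ with transcendental entries, because Lemma \ref{dioph} and the local compactness of the $k_v$ depend on having a global field. The question of (AO) for $\SL_3(\mathbb Z)$, recorded in \cite{BR}, is also beyond this method. That group has property (T), so there is no complementary series approaching the trivial representation.
\end{remark}

\end{document}
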